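\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{deff}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}

\title{Surface Groups Have Solvable Submonoid Membership Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A subset of a group is called rational if it is the image of a regular language; finitely generated submonoids are the basic examples. It is proved that membership in rational subsets is decidable in the fundamental group of every compact surface, and in every hyperbolic group that splits as a finite graph of virtually free groups with virtually cyclic edge groups. In these hyperbolic groups the rational subsets form an effective Boolean algebra.
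\end{abstract}

\section{Introduction}

M. Benois \cite{Be} showed in 1969 that the reduced words representing the elements of a rational subset of a free group form a computable regular language. Here a subset of a finitely generated group $G$ is \emph{rational} if it consists of the elements represented by the words that some finite automaton accepts. One says that $G$ has solvable \emph{rational subset membership problem} if an algorithm decides, given such an automaton and $g\in G$, whether $g$ lies in the subset. This problem contains the membership problem for finitely generated submonoids, which in turn contains the one for finitely generated subgroups. For subgroups of a surface group, the argument of Mal'cev \cite{Ma} and Scott's separability theorem \cite{Sc} give a solution. Finite quotients do not help with submonoids, because a submonoid of a finite group is a subgroup.

Rational subset membership is solvable in finitely generated virtually abelian groups \cite{Gru}, and its solvability passes to finite graphs of groups with finite edge groups \cite{KSS}. Lohrey and Steinberg \cite{LS} determined the right-angled Artin groups in which it is solvable. Submonoid membership is unsolvable in some hyperbolic groups \cite{Ri} and in some one-relator groups \cite{Gra}. For closed hyperbolic surfaces the submonoid membership problem has, to our knowledge, remained open. Particular submonoids were treated by Ivanov, Margolis and Meakin \cite{IMM}, by Margolis, Meakin and \v Suni\'c \cite{MMS}, and by Dolinka and Gray \cite{DoG}. The closest earlier work that we know is that of Foniqi and Gray \cite{FG}, who discuss the question and settle it for Magnus submonoids.

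We answer the question for all submonoids and all rational subsets.

\begin{thm}\label{surfaces}
The fundamental group of a compact surface has solvable rational subset membership problem. In particular, it has solvable submonoid membership problem.
\end{thm}

The proof makes no use of planarity, and it extends the theorem of Benois to a much larger class of groups.

\begin{thm}\label{main}
Let $G$ be a hyperbolic group. Suppose that a finite index subgroup of $G$ is the fundamental group of a finite graph of finitely generated virtually free groups with virtually cyclic edge groups. Fix a finite generating set of $G$. Then the geodesic words representing elements of a rational subset $R\subseteq G$ form a regular language, which can be computed from any automaton for $R$.
\end{thm}

It follows that in such a group the rational subsets are closed under intersection and complement, and finitely generated submonoids are undistorted. One can also decide whether two finitely generated submonoids are conjugate (see Corollary \ref{consequences}).

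The plan of the proof has a loose parallel in the work of Chagas and Zalesskii on subgroup conjugacy separability \cite[Proposition 2.5 and Lemma 3.1]{CZ}. They start with a conjugating element that exists only in the profinite completion. Since a finitely generated subgroup has finitely many orbits on its minimal subtree, this element can be \emph{adjusted} so that it relates two genuine elements of the group. The argument is then finished inside a virtually cyclic centralizer.

Our proof has two analogous steps, with runs of an automaton in place of profinite elements. The minimal subtrees are the axes of the edge groups, and the limit object is a run that follows an axis indefinitely while keeping away from it. Finiteness of the number of orbits lets us adjust the approximations to this object so that they start at a genuine point of a given run (Lemma \ref{key}). The argument is finished inside the virtually cyclic stabilizer of an axis (Proposition \ref{nodeep}). Two ingredients are borrowed: saturating an automaton with shortcuts goes back to Benois, and the stopping test in Proposition \ref{regular} follows the detection of quasiconvex subgroups by Kapovich \cite{Ka}.

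\section{Preliminaries}

In this section we fix the language of automata and describe the tree of spaces on which they move. Standard facts about hyperbolic spaces and groups can be found in \cite{BH}.

An \emph{automaton} over a group $G$ is a finite oriented graph $\A$ whose edges are labelled by elements of $G$. Its vertices are called \emph{states}. A \emph{configuration} is a pair $(g,q)$, where $g\in G$ and $q$ is a state. An edge from $p$ to $q$ labelled $h$ gives a \emph{step} from $(g,p)$ to $(gh,q)$ for every $g\in G$. A \emph{run} is a finite, possibly empty, sequence of consecutive steps. We write $x\to y$ if there is a run from $x$ to $y$. Left multiplication by $G$ preserves steps and runs. The rational subsets of $G$ are the finite unions of sets of the form
$$R(p,q)=\{g\in G\mid (1,p)\to(g,q)\}.$$

Suppose that $G$ is hyperbolic and acts properly and cocompactly on a connected locally finite graph $X$. Choose a vertex $o_q$ of $X$ for each state $q$, and place the configuration $(g,q)$ at $go_q$. In geometric statements a configuration stands for the vertex at which it is placed. A bounded subset of $X$ contains only finitely many configurations.

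\begin{deff}\label{qc}
The automaton $\A$ is quasiconvex if there is a constant $K$ with the following property. Whenever $x\to y$ and $u$ is a point of a geodesic $[x,y]$, there is a configuration $z$ such that $x\to z\to y$ and $d(z,u)\le K$.
\end{deff}

By the stability of quasigeodesics, this property depends neither on $X$ nor on the vertices $o_q$.

\begin{rem}\label{operations}\rm
(i) Let $G_0$ be a finite index subgroup of $G$ with right transversal $\Sigma$. Write the configuration $(gs,q)$, where $g\in G_0$ and $s\in\Sigma$, as $(g,(s,q))$. This identifies the configurations and steps of $\A$ with those of an automaton over $G_0$. Hence if every automaton over $G_0$ is quasiconvex, so is every automaton over $G$.

(ii) Suppose that $x=(1,p)\to y=(g,q)$, and take an edge path in $X$ from $x$ to $y$. Add to $\A$ an oriented path from $p$ to $q$ with labels $1,\dots,1,g$. Its interior states are new, and we place them at the interior vertices of the edge path. The result has a run from $x$ to $y$ that follows the edge path. We call this operation \emph{adding a shortcut}. If $x$ and $y$ were joined by a step, the edge giving that step may afterwards be deleted.

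The relation $\to$ between old configurations does not change. A run between old configurations that enters a shortcut traverses all of it, and shortcuts have bounded length. Hence if the new automaton is quasiconvex, so is the old one.
\end{rem}

\begin{pro}\label{regular}
Let $G$ be a hyperbolic group with a finite symmetric generating set, $\A$ a quasiconvex automaton over $G$, and $p$ a state. For each state $q$ let $L(q)$ be the set of geodesic words representing elements of $R(p,q)$. Then:
\begin{enumerate}
\item[(i)] the languages $L(q)$ are regular and can be computed from $\A$, without knowledge of $K$;
\item[(ii)] there is $k$ such that for every $g\in R(p,q)$ some run from $(1,p)$ to $(g,q)$ has at most $k(|g|+1)$ steps.
\end{enumerate}
\end{pro}

\begin{proof}
Let $X$ be the Cayley graph, with all $o_q=1$. Take integers $K$ as in Definition \ref{qc} and $\delta$ such that geodesic triangles are $\delta$-slim.

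For $k\ge0$ define an automaton $\B_k$ whose states are the pairs $(h,q)$ with $|h|\le k$. For a generator $a$, it has an edge labelled $a$ from $(h,q)$ to $(h',q')$ when $\A$ has a run of at most $k$ steps from $(h,q)$ to $(ah',q')$. Let $L_k(q)$ be the set of geodesic words that label a path in $\B_k$ from $(1,p)$ to a pair from which $\A$ reaches $(1,q)$ in at most $k$ steps. The geodesic words of $G$ form an automatic structure \cite[Theorem 3.4.5]{E}, so $L_k(q)$ is regular and computable.

Suppose that $w\in L_k(q)$ represents $g$. Translating and concatenating the runs behind the edges of $\B_k$, we get a run of at most $k(|g|+1)$ steps from $(1,p)$ to $(g,q)$. In particular $L_k(q)\subseteq L(q)$.

We claim that equality holds for all large $k$. Let $a_1\cdots a_n\in L(q)$. Put $g_i=a_1\cdots a_i$, $y=(g_n,q)$, $K'=K+\delta$ and $s=K'+\delta+1$. We construct configurations
$$(1,p)=x_0\to x_s\to x_{2s}\to\cdots\to y\qquad\text{with}\quad d(x_i,g_i)\le K'.$$
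Suppose that $x_i$ is given and $i+s\le n$. The point $g_{i+s}$ is at distance more than $\delta$ from $[x_i,g_i]$, so it is within $\delta$ of $[x_i,g_n]$. Quasiconvexity, applied to $x_i\to y$, provides $x_{i+s}$.

For the remaining indices $i\le n$ put $x_i=x_{i-1}$. Then $x_i=(g_ih_i,q_i)$ with $|h_i|\le K'+s$, and
$$(h_{i-1},q_{i-1})\to(a_ih_i,q_i),\qquad (h_n,q_n)\to(1,q).$$
Only finitely many relations of this form can occur. Once $k\ge K'+s$ is so large that each of them is realized by a run of at most $k$ steps, we have $a_1\cdots a_n\in L_k(q)$. This proves the claim, and with it (ii).

It remains to recognize a suitable $k$. Consider the following two conditions.
\begin{enumerate}
\item[(a)] The empty word lies in $L_k(p)$.
\item[(b)] If $\A$ has an edge from $q$ to $q'$ labelled $h$, and a word of $L_k(q)$ represents $g$, then every geodesic word for $gh$ lies in $L_k(q')$.
\end{enumerate}
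Both are decidable, using the multiplier automata of the automatic structure. They hold if $L_k(q)=L(q)$ for all $q$. Conversely, they imply $L(q)\subseteq L_k(q)$ for all $q$, by induction on the number of steps in a run. So the algorithm tests $k=0,1,2,\dots$ until both conditions hold.
\end{proof}

From now until Theorem \ref{general}, $G$ is a hyperbolic group that is the fundamental group of a finite graph of finitely generated virtually free groups with virtually cyclic edge groups. Collapsing the edges with finite edge groups keeps the vertex groups virtually free. We therefore assume that all edge groups are two-ended.

Let $S_0$ be the Bass--Serre tree. The edges whose stabilizers lie in a given commensurability class form a subtree, called a \emph{cylinder}. Its stabilizer is the commensurator of a two-ended subgroup of a hyperbolic group, and so is two-ended. Let $S$ be the tree of cylinders \cite{GL}. Its vertices are the vertices $v$ of $S_0$ and the cylinders $w$, and $v$ is joined to $w$ when $v\in w$. The letters $v$ and $w$ will always denote vertices of these two kinds. The quotient $G\backslash S$ is finite. The edge stabilizers $G_v\cap G_w$ are two-ended, and for fixed $v$ they are pairwise non-commensurable.

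For every vertex $t$ of $S$ choose, $G$-equivariantly, a locally finite tree $T_t$ on which $G_t$ acts properly and cocompactly. We take $T_w$ to be a line. For an edge $vw$ of $S$, the minimal subtree of $G_v\cap G_w$ in $T_v$ is a line $\lambda_{vw}$, which we call an \emph{axis}.

There are finitely many orbits of axes, and each axis has a cocompact stabilizer. So an edge of $T_v$ lies in only finitely many axes. Two axes of $T_v$ that shared a ray would have commensurable stabilizers. Hence there is $D\ge1$ such that
\begin{equation}\label{overlap}
\text{distinct axes of a tree $T_v$ have at most $D$ edges in common.}
\end{equation}

Form the disjoint union of the trees $T_t$. For each orbit of edges $vw$ of $S$, attach one $G$-orbit of edges joining a vertex of $\lambda_{vw}$ to a vertex of $T_w$. The new edges are called \emph{rungs}. The result is a connected locally finite graph $X$ on which $G$ acts properly and cocompactly. Collapsing the trees $T_t$ gives a $1$-Lipschitz map $X\to S$.

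In a splitting of a hyperbolic group over quasiconvex subgroups, the vertex groups are quasiconvex \cite[Proposition 1.2]{Bo}. So there is a constant $C$ with the following property:
\begin{equation}\label{morse}
\parbox{0.82\textwidth}{a geodesic of $T_t$ is at Hausdorff distance at most $C$ from any geodesic of $X$ whose endpoints are within distance $1$ of its own.}
\end{equation}

Let $\A$ be an automaton over $G$. By Remark \ref{operations}(ii), we may assume that every step either crosses a rung or moves a distance at most $1$ inside one of the trees.

A run with both ends in $T_t$ is then a concatenation of steps inside $T_t$ and \emph{excursions}. An excursion leaves $T_t$ at its first step and does not return until its last. Since $S$ is a tree, it leaves and returns by rungs over the same edge of $S$. An excursion from $T_v$ over the edge $vw$ has both ends on $\lambda_{vw}$, and we call it a \emph{chord along} $\lambda_{vw}$. The \emph{shadow} of a step inside $T_t$, or of an excursion from $T_t$, is the segment of $T_t$ joining its ends. The shadows belonging to a run form a path in $T_t$ between the ends of the run.

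A run is \emph{minimal} if no run with the same first and last configurations crosses fewer rungs. Subruns and translates of minimal runs are minimal.

A configuration $x$ on an axis $\lambda\subseteq T_v$ is \emph{periodic along} $\lambda$ if $x\to cx$ and $x\to c^{-1}x$ for some $c\in G_v$ that acts on $\lambda$ as a non-trivial translation.

\begin{lem}\label{saturation}
After finitely many shortcuts have been added to $\A$, no minimal chord along an axis $\lambda$ starts at a configuration that is periodic along $\lambda$.
\end{lem}

\begin{proof}
There are finitely many orbits of pairs $(\lambda,x)$ with $x$ a configuration on $\lambda$. So there is $k$ such that, whenever $x$ is periodic along $\lambda$, the element $c$ can be chosen with translation length at most $k$. Consider the pairs $x\to y$ that lie in a common tree $T_v$, at distance at most $k$ in $T_v$. They fall into finitely many orbits. For each orbit add a shortcut that follows the geodesic of $T_v$.

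Shortcuts cross no rungs, so the ends of every chord are old configurations. For old configurations the relation $\to$, and hence periodicity, is unchanged.

Let a chord along $\lambda$ go from a periodic configuration $x$ to $y$. Choose $n$ with $d(c^nx,y)\le k$. We have $c^nx\to x\to y$, so a shortcut leads from $c^nx$ to $y$. A sequence of shortcuts leads from $x$ to $c^nx$. Together they form a run from $x$ to $y$ that crosses no rung, and so the chord is not minimal.
\end{proof}

We assume from now on that these shortcuts have been added.

The next definitions concern one tree $T=T_v$, and distances are measured in $T$. Given an oriented edge $e$ of an axis $\lambda$, we identify $\lambda$ with the real line so that $e=[0,1]$. We write $\pi_\lambda\colon T\to\lambda$ for the nearest point projection.

\begin{deff}\label{deep}
Let $r\ge1$ and let $\lambda$ be an axis of $T$.

A run with both ends in $T$ avoids a segment $J$ of $\lambda$ by $r$ if its configurations in $T$ are at distance at least $r$ from $J$, and none of its chords along $\lambda$ has an edge of $J$ in its shadow.

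A chord from $x$ to $y$ along $\lambda$ is $r$-deep at an oriented edge $e$ of $\lambda$ if it is minimal, its shadow crosses $e$ in the positive direction, $d(x,e)\ge r$, and there is a minimal run $\eta$ from $y$ to a configuration $y'$ in $T$ such that
\begin{enumerate}
\item[(a)] no shadow in $T$ of a step or chord of $\eta$ contains $e$;
\item[(b)] the configurations of $\eta$ in $T$ are at distance at least $r$ from $e$;
\item[(c)] $\pi_\lambda(y')\le D$.
\end{enumerate}
\end{deff}

Thus a deep chord jumps far over $e$, and can be continued by a run that comes back along $\lambda$ without approaching $e$. An $r$-deep chord is $r'$-deep whenever $1\le r'\le r$.

\begin{lem}\label{crossing}
Let $e=[0,1]$ be an oriented edge of an axis $\lambda$ of $T$. Let $\gamma$ be a minimal run between configurations $z,z'$ in $T$ with $\pi_\lambda(z)\le0$ and $\pi_\lambda(z')\ge D+1$. If $\gamma$ avoids the segment $e$ of $\lambda$ by $r$, then $\gamma$ contains a chord that is $r$-deep at $e$.
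\end{lem}

\begin{proof}
The edge $e$ separates $z$ from $z'$, so it lies in the shadow of some step or chord of $\gamma$. Take the last one, which crosses $e$ in the positive direction. Its ends are at distance at least $r\ge1$ from $e$, so it is a chord. Since $\gamma$ avoids $e$, it is a chord along an axis $\mu\ne\lambda$.

Let $\eta$ be the rest of $\gamma$. Conditions (a) and (b) hold by construction. By \eqref{overlap}, the axis $\mu$ leaves $\lambda$ at a vertex with coordinate at most $D$. As $\pi_\lambda(z')\ge D+1$, this vertex is $\pi_\mu(z')$, and (c) follows.
\end{proof}

\section{General results}

The adjusting step is the following lemma. We write $\bar e$ for the edge $e$ with the opposite orientation.

\begin{lem}\label{key}
For every $r\ge1$ there is $R\ge r$ with the following property. If a chord from $x$ to $y$ is $R$-deep at $e$, then there is a chord from $x_1$ to $y_1$ that is $r$-deep at $\bar e$ and satisfies $y\to x_1$.
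\end{lem}

\begin{proof}
Consider the triples $(\lambda,m,z)$, where $\lambda$ is an oriented axis of some tree $T=T_v$, $m$ is a vertex of $\lambda$, and $z$ is a configuration in $T$ with $d(z,m)\le r$. Say that such a triple has \emph{reach} $L$ if there is a minimal run from $z$ to a configuration $z'$ in $T$ such that
$$\text{the run avoids }[m-L,m]\subseteq\lambda\text{ by }r,\qquad \pi_\lambda(z')\le m-L+D.$$
Reach $L$ implies every smaller reach, and reach is invariant under $G$. There are only finitely many $G$-orbits of triples. Hence there is $L_0\ge r$ such that a triple with reach $L_0$ has reach $L$ for every $L$. Put $R=L_0+r$.

Let the given chord lie along $\lambda\subseteq T$, with $e=[0,1]$, and let $\eta$ be the run from $y$ provided by Definition \ref{deep}. Let $m$ be the least integer $m\ge0$ such that some configuration $z$ of $\eta$ in $T$ is within distance $r$ of the vertex $m$. It exists because $y$ is a vertex of $\lambda$ with positive coordinate. By (b) we have $m\ge R-r+1>L_0$.

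We check that the part of $\eta$ beginning at $z$ shows that $(\lambda,m,z)$ has reach $m$. By the choice of $m$, its configurations in $T$ are at distance at least $r$ from $[0,m]$. By (a), the ends of its chords along $\lambda$ have positive coordinates. These coordinates are then at least $m$, so the shadows of such chords contain no edge of $[0,m]$. Finally, its last configuration projects to a coordinate at most $D$, by (c).

Since $m>L_0$, the triple also has reach $m+2D$. So there is a minimal run $\gamma$ from the same configuration $z$ to some $z'$ in $T$ that avoids $[-2D,m]$ by $r$ and has $\pi_\lambda(z')\le-D$. Moreover $\pi_\lambda(z)\ge m-r\ge1$.

Reverse the orientation of $\lambda$, which replaces a coordinate $s$ by $1-s$. Then Lemma \ref{crossing} applies to $\gamma$ and $\bar e$. It gives a chord of $\gamma$, from $x_1$ to $y_1$ say, that is $r$-deep at $\bar e$. We have $y\to z$ along $\eta$ and $z\to x_1$ along $\gamma$, so $y\to x_1$.
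\end{proof}

\begin{pro}\label{nodeep}
There is $K_1\ge1$ such that no chord is $K_1$-deep at any edge.
\end{pro}

\begin{proof}
Suppose that $r$-deep chords exist for every $r$. The trees $T_v$ contain finitely many $G$-orbits of oriented edges. So we may assume that one oriented edge $e$, in one tree $T_v$, has $r$-deep chords for every $r$.

Orient the finitely many axes $\lambda$ through $e$ in the direction of $e$. For each of them choose $c_\lambda\in G_v$ acting on $\lambda$ as a translation in the positive direction. The configurations on $\lambda$ fall into finitely many $\langle c_\lambda\rangle$-orbits. Let $N$ be the number of pairs consisting of an axis through $e$ and one of these orbits.

Fix $r$. Start with a sufficiently deep chord at $e$, apply Lemma \ref{key} $2N$ times, and keep every second chord. We obtain configurations
$$x_0\to y_0\to x_1\to y_1\to\cdots\to x_N\to y_N$$
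in which each $x_i$ is joined to $y_i$ by a chord that is $r$-deep at $e$. For some $i<j$, the $i$th and $j$th chords lie along the same axis $\lambda$, and $x_i$ and $x_j$ lie in the same $\langle c_\lambda\rangle$-orbit.

Now let $r\to\infty$. Along a subsequence, the axis $\lambda$ and the orbits of $x_i$ and $y_i$ do not depend on $r$. Put $c=c_\lambda$, fix representatives $x,y$ of these two orbits, and write
$$x_i=c^{a}x,\qquad y_i=c^{b}y,\qquad x_j=c^{a'}x.$$
The three configurations are at distance at least $r$ from $e$, with $x_i,x_j$ on its negative side and $y_i$ on its positive side. Hence $a,a'\to-\infty$ and $b\to+\infty$. Consider the sets
$$P=\{n\in\mathbb Z\mid x\to c^ny\},\qquad P'=\{n\in\mathbb Z\mid y\to c^nx\}.$$
The set $P$ contains $b-a$, so it is unbounded above. The set $P'$ contains $a'-b$, so it is unbounded below.

The set $\{n\mid x\to c^nx\}$ is a submonoid of $\mathbb Z$ containing $P+P'$. It has both positive and negative elements, and is therefore a non-zero subgroup. Thus $x$ is periodic along $\lambda$, and so is its translate $x_i$. But a minimal chord along $\lambda$ starts at $x_i$. This contradicts Lemma \ref{saturation}.
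\end{proof}

\begin{lem}\label{onetree}
There is $K_2$ with the following property. If a minimal run has both ends in a tree $T_t$, then every point of the segment of $T_t$ joining its ends is within distance $K_2$, in $X$, of a configuration of the run.
\end{lem}

\begin{proof}
The segment is covered by the shadows of the steps and excursions of the run. So it suffices to treat the shadow of one minimal excursion.

Suppose first that $t=w$. The excursion consists of a rung, a minimal run $\gamma$ with both ends on some axis $\lambda=\lambda_{vw}$, and another rung. The run $\gamma$ does not visit $T_w$, so it has no chord along $\lambda$. Let $J\subseteq\lambda$ be the segment from the first configuration of $\gamma$ to the last, and let $e$ be an edge of $J$ other than its last $D$ edges.

By Lemma \ref{crossing} and Proposition \ref{nodeep}, the run $\gamma$ does not avoid $e$ by $K_1$. Since it has no chord along $\lambda$, one of its configurations is within $K_1$ of $e$. So all of $J$ is within $K_1+D+1$ of the configurations of $\gamma$. By \eqref{morse}, the shadow of the excursion is within $2C$ of $J$. This proves the lemma for $t=w$, with the constant $K_1+D+1+2C$.

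Suppose now that $t=v$. The excursion consists of a rung, a minimal run with both ends in some $T_w$, and another rung. By \eqref{morse}, its shadow is within $2C$ of the segment of $T_w$ joining the ends of the inner run. By the first case, $K_2=K_1+D+1+4C$ will do.
\end{proof}

We can now pass from a single tree to the whole of $X$.

\begin{thm}\label{general}
Let $G$ be a hyperbolic group that is the fundamental group of a finite graph of finitely generated virtually free groups with virtually cyclic edge groups. Then every automaton over $G$ is quasiconvex.
\end{thm}

\begin{proof}
By Remark \ref{operations}(ii), we may work with the modified automaton above. Suppose that $x\to y$. Let $\gamma$ be a minimal run from $x$ to $y$, and let $\alpha$ be a geodesic of $X$ from $x$ to $y$. We show that every point $u$ of $\alpha$ is uniformly close to a configuration of $\gamma$.

Let $t_0,\dots,t_n$ be the geodesic of $S$ joining the images of $x$ and $y$. For $1\le i\le n$, consider the last rung over the edge $t_{i-1}t_i$ that $\gamma$ crosses, and let $p_i$ be its endpoint in $T_{t_i}$. Define $q_i$ in the same way for $\alpha$. Put $p_0=q_0=x$ and $p_{n+1}=q_{n+1}=y$. These points occur in the order of their indices along $\gamma$ and $\alpha$ respectively.

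For $i<n$, the part of $\gamma$ from $p_i$ to $p_{i+1}$ is a minimal run with both ends in $T_{t_i}$, followed by one rung. For $i=n$ the same holds without the rung. By Lemma \ref{onetree} and \eqref{morse},
\begin{equation}\label{near}
\text{every geodesic $[p_i,p_{i+1}]$ lies within $K_2+C$ of the configurations of $\gamma$.}
\end{equation}
By \eqref{morse} again, the geodesics $[q_i,q_{i+1}]\subseteq\alpha$ and $[p_i,q_i]$ lie within $C$ of $T_{t_i}$ for $0\le i\le n$.

Let triangles in $X$ be $\delta$-slim. Fix an integer $N\ge1$ such that
$$N-2C>\Delta,\qquad\text{where }\Delta=\delta\lceil\log_2(2N+2)\rceil.$$
Suppose that $u\in[q_i,q_{i+1}]$, and put $j=\max(i-N,0)$ and $l=\min(i+N,n+1)$. Consider the geodesic polygon with vertices
$$q_j,\ p_j,\ p_{j+1},\ \dots,\ p_l,\ q_l.$$
The point $u$ lies on its side $[q_j,q_l]\subseteq\alpha$, and there are at most $2N+2$ other sides. So $u$ is within $\Delta$ of one of the other sides.

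If $j>0$, then $t_j$ is at distance $N$ from $t_i$ in $S$. As the map $X\to S$ is $1$-Lipschitz, the side $[q_j,p_j]$ is at distance at least $N-2C>\Delta$ from $u$. If $j=0$, this side is the single point $p_0$. The same alternative holds for the side $[p_l,q_l]$. Hence $u$ is within $\Delta$ of a side $[p_k,p_{k+1}]$. By \eqref{near}, it is within $\Delta+K_2+C$ of a configuration of $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{general} and Remark \ref{operations}(i), every automaton over $G$ is quasiconvex. A rational subset is a finite union of sets $R(p,q)$, so Proposition \ref{regular} applies.
\end{proof}

\begin{cor}\label{consequences}
Let $G$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[(i)] The rational subset membership problem of $G$ is solvable.
\item[(ii)] Intersections and complements of rational subsets are rational and computable. Inclusion between rational subsets is decidable.
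\item[(iii)] If $M$ is the submonoid generated by a finite set $Y$, then there is $k$ such that every $g\in M$ is a product of at most $k(|g|+1)$ elements of $Y$.
\item[(iv)] It is decidable whether a finite system of equations and inequations with arbitrary rational constraints has a solution in $G$. In particular, it is decidable whether two finitely generated submonoids are conjugate.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Find a geodesic word for the given element, and test whether it lies in the language computed by Theorem \ref{main}.

(ii) Perform the corresponding operations on the regular languages of geodesic words, taking complements inside the language of all geodesic words.

(iii) Apply Proposition \ref{regular}(ii) to the automaton with one state and a loop for each element of $Y$.

(iv) Dahmani and Guirardel \cite[Theorem 1]{DaG} proved that such systems are decidable in a hyperbolic group when each constraint is given by a regular language of uniform quasigeodesics. Theorem \ref{main} puts every rational constraint in this form. If submonoids $M$ and $M'$ have finite generating sets $Y$ and $Y'$, then $g^{-1}Mg=M'$ if and only if $g^{-1}Yg\subseteq M'$ and $gY'g^{-1}\subseteq M$. This is a system of the required kind in the unknown $g$.
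\end{proof}

\section{Surfaces}

To apply these results to a closed surface, it is enough to cut it along a curve.

\begin{thm}\label{fuchsian}
The conclusions of Theorem \ref{main} and Corollary \ref{consequences} hold for the fundamental group of a closed surface of negative Euler characteristic, and for every cocompact discrete group of isometries of the hyperbolic plane.
\end{thm}

\begin{proof}
Such a group is hyperbolic, and it has a finite index subgroup that is the fundamental group of a closed orientable surface of genus at least $2$. Cutting this surface along an essential simple closed curve splits the subgroup over an infinite cyclic group, with finitely generated free vertex groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surfaces}]
If the surface has boundary, its fundamental group is free and \cite{Be} applies. If it is closed and has non-negative Euler characteristic, the group is virtually abelian and \cite{Gru} applies. The remaining surfaces are covered by Theorem \ref{fuchsian}.
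\end{proof}

The relator of a surface group of genus at least $2$ is a special case of a cyclically pinched one. Let $F_1,F_2$ be finitely generated free groups, and let $u_1\in F_1$ and $u_2\in F_2$ be non-trivial elements, at least one of which is not a proper power. The one-relator group $F_1*_{u_1=u_2}F_2$ is hyperbolic by \cite{BF}, so Theorem \ref{main} applies to it.

Ivanov, Margolis and Meakin \cite{IMM} proved that, for a cyclically reduced word $\rho$, the inverse monoid $\mathrm{Inv}\langle Y\mid \rho=1\rangle$ has solvable word problem if membership in the submonoid of the group $\langle Y\mid \rho\rangle$ generated by the prefixes of $\rho$ is decidable. This gives the following corollary, with no condition on the form of the relator.

\begin{cor}
Let $\rho$ be a cyclically reduced word over a finite set $Y$. Suppose that the group $\langle Y\mid\rho\rangle$ is isomorphic to a surface group or to a group $F_1*_{u_1=u_2}F_2$ as above. Then $\mathrm{Inv}\langle Y\mid\rho=1\rangle$ has solvable word problem.
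\end{cor}

\begin{rem}\rm
Lemma \ref{crossing} uses that a single edge separates a vertex space. For this reason the argument does not iterate along longer hierarchies, and it leaves open the cases of general limit groups and of closed hyperbolic $3$-manifold groups.
\end{rem}

\end{document}
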